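\documentclass[12pt,leqno,oneside]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath}

\theoremstyle{definition}
\newtheorem{para}{}[section]
\newtheorem{definition}[para]{Definition}
\newtheorem{remark}[para]{Remark}
\theoremstyle{plain}
\newtheorem{maintheorem}[para]{Main Theorem}
\newtheorem{theorem}[para]{Theorem}
\newtheorem{lemma}[para]{Lemma}
\newtheorem{proposition}[para]{Proposition}
\newtheorem{corollary}[para]{Corollary}
\numberwithin{equation}{para}
\newtheorem{claim}[equation]{}

\newcommand\FF{{\bf F}}
\newcommand\HH{{\bf H}}
\newcommand\ZZ{{\bf Z}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\inj}{inj}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hg}{Hg}

\title{The homology of thick hyperbolic $3$-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

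\begin{abstract}
We study how the ratio of homology rank to volume, for a closed, orientable, hyperbolic $3$-manifold, depends on the injectivity radius. We show that for every prime $p$, every such manifold has a tower of regular covers in which a cover of volume $V$ has injectivity radius of order $\log V$, while its mod $p$ first homology has dimension of order $V/(\log V)^{3/2}$. Thus the largest possible growth of the injectivity radius does not force a power saving in the linear bound for homology rank in terms of volume. We also show that there are at least $\exp(cV/(\log V)^{3/2})$ closed hyperbolic $3$-manifolds with volume at most $V$ and injectivity radius at least $c\log V$, for some $c>0$ and all large $V$. The covers are defined by congruences over $\FF_p[t]$.
\end{abstract}

\maketitle

\section{Introduction}

The {\it injectivity radius} of a closed hyperbolic $3$-manifold $M$, denoted $\inj M$, is half the length of a shortest closed geodesic in $M$. If $p$ is a prime, we will write $\FF_p$ for the field of order $p$, and $h_p(M)$ for the dimension of $H_1(M;\FF_p)$.

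A central aim of the study of $k$-free manifolds in \cite{ACCS}, \cite{CS} and \cite{GS} is to understand the ratio $h_p(M)/\vol M$. For closed, orientable $M$ this ratio is at most $334.08$ by \cite{ALM}. Guzman and Shalen have lowered the constant to less than $169$ in \cite{GSI}, and to less than $158$ under mild topological hypotheses in \cite{GSII}. In all of this work the topology of $M$ is controlled through its short loops, and it is natural to ask what becomes of the ratio when there are no short loops at all.

For rational homology the ratio tends to $0$ as the injectivity radius tends to infinity. In towers of regular covers this follows from L\"uck's approximation theorem \cite{Lueck}, and in general the ratio is $O(1/\inj M)$; see \cite{DS}. For mod $p$ homology it is not known whether the ratio tends to $0$. In the other direction, the earlier lower bounds known to us, for either kind of homology, are at best exponentially small in the injectivity radius. They leave open the possibility of an estimate
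\begin{equation}\tag{$*$}
h_p(M)\le C e^{-\delta\inj M}\vol M
\end{equation}
with $C,\delta>0$. Such an estimate would give a power saving, $h_p(M)=O((\vol M)^{1-\varepsilon})$, in every family in which $\inj M$ is of order $\log\vol M$. The principal congruence covers of a closed arithmetic manifold form such a family.

In this paper we show that no estimate of this kind holds, even among the regular covers of any one manifold.

\begin{maintheorem}\label{main}
Let $M$ be a closed, orientable, hyperbolic $3$-manifold, and let $p$ be a prime. Then there exist a constant $c>0$ and a tower $M\leftarrow M_1\leftarrow M_2\leftarrow\cdots$ of finite regular covers of $M$, whose volumes $V_n$ tend to infinity, such that for every $n$ we have
$$\inj M_n\ge c\log V_n\qquad\text{and}\qquad h_p(M_n)\ge \frac{c\,V_n}{(\log V_n)^{3/2}}.$$
\end{maintheorem}

The first inequality is best possible up to the constant, because the volume of a hyperbolic ball is exponential in its radius. The second is within a power of $\log V_n$ of the universal linear upper bound. Together they show that the ratio $h_p/\vol$ is bounded below in the tower by a constant multiple of $(\inj M_n)^{-3/2}$. We will in fact prove a more precise statement, Theorem \ref{restated}: for any $\alpha\ge3/2$, the tower may be chosen so that $h_p(M_n)$, the rank of $\pi_1(M_n)$ and the Heegaard genus of $M_n$ all have order exactly $V_n/(\log V_n)^\alpha$.

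There are two earlier results with which the main theorem should be compared. Calegari and Emerton \cite{CE} showed that in a tower defined by a homomorphism with dense image in a $p$-adic analytic group of dimension $d>3$, the dimension $h_p$ grows at least as fast as $V^{1-1/d}$. Such a tower may have logarithmic injectivity radius, but the resulting bound for $h_p/\vol$ is then exponentially small in that radius. Moreover, by \cite[Theorem 1.4]{BLLS}, the growth of $h_p$ in such a tower is either linear or $O(V^{1-1/d})$. Hence the growth rates that we obtain cannot occur in $p$-adic analytic towers.

Lackenby \cite[Theorem 1.7]{Lackenby} found towers in which $h_2$ grows faster than $V/(\sqrt{\log V}\log\log V)$. As a function of the volume alone, this exceeds our bound. However, his towers are given by derived $2$-series, so that at the $n$-th stage the injectivity radius is $O(2^n)$, while the volume is an iterated exponential of height about $n$. What is new in Main Theorem \ref{main} is that nearly linear homology occurs together with logarithmic injectivity radius.

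The volume and the injectivity radius may also be prescribed independently of each other.

\begin{theorem}\label{prescribed}
Let $M$ be a closed, orientable, hyperbolic $3$-manifold, and let $p$ be a prime. Then there are constants $c,C>0$ with the following property. For every $R\ge1$ and every $V\ge e^{CR}$, there is a finite cover $Q$ of $M$ such that
$$\inj Q\ge R,\qquad \vol Q\le V\qquad\text{and}\qquad h_p(Q)\ge cV/R^{3/2}.$$
\end{theorem}

\begin{corollary}\label{counting}
Let $M$ be a closed, orientable, hyperbolic $3$-manifold. Then there are constants $c,C>0$ such that for every $R\ge1$ and every $V\ge e^{CR}$, there are at least $\exp(cV/R^{3/2})$ pairwise non-isometric covers of $M$ having volume at most $V$ and injectivity radius at least $R$.
\end{corollary}

Taking $R=(\log V)/C$ gives the count stated in the abstract.

We have not been able to decide whether $h_p/\vol$ can remain bounded away from $0$ as the injectivity radius tends to infinity; Remark \ref{limits} explains why our method cannot produce such examples. Nor do we know how much of the homology that we find comes from rational homology.

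The proof of the main theorem occupies Sections \ref{prelim}--\ref{main section}. We write $M=\HH^3/\Gamma$. In Section \ref{prelim} we use Agol's theorem, and an explicit representation of right-angled Coxeter groups, to embed $\Gamma$ in $\GL_N(\FF_p[t])$. The elements congruent to the identity modulo $t^n$ form a subgroup $\Gamma(n)$ whose index is at most exponential in $n$, and whose non-trivial elements have translation length at least a constant times $n$.

Homology is produced by the Subquotient Lemma of Section \ref{subquotient section}. It says that if a regular cover of a closed $3$-manifold $Q$ with $h_p(Q)\ge4$ has covering group $P$, and if $P$ acts trivially on a large subquotient of the module $\FF_p[P]$, then the cover has large mod $p$ homology. The subquotient is supplied by the Filtration Lemma of Section \ref{filtration section}. For $P=\Gamma(1)/\Gamma(n)$, the module $\FF_p[P]$ has a filtration with trivial layers, whose relative dimensions are the probabilities for a sum of $O(n)$ independent integer random variables, each of size $O(n)$. Such a sum has standard deviation $O(n^{3/2})$, so that some layer has relative dimension at least a constant times $n^{-3/2}$. Here the use of characteristic $p$ is essential: for congruences modulo $p^n$ in characteristic $0$, the corresponding variables would be exponentially large in $n$.

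Several of these ideas have close precedents. Lower bounds for the homology of $p$-group covers of $3$-manifolds go back at least to Shalen and Wagreich \cite{SW}. The idea of extracting homology from the middle of a filtration is due to Lackenby, whose inequality \cite[Theorem 1.6]{Lackenby} treats elementary abelian covers; our two lemmas combine to give an analogue for arbitrary $p$-groups. Poincar\'e duality plays a similar role in \cite{CE}. The basis used in Section \ref{filtration section} is that of Jennings \cite{Jennings} and Lazard \cite{Lazard}, and the estimate for translation lengths follows the usual argument for congruence subgroups, as in \cite{BS}.

\section{Preliminaries}\label{prelim}

\begin{para}
Throughout the paper $p$ denotes a prime, and manifolds and their covers are connected. If $Q=\HH^3/\Delta$ is a closed hyperbolic $3$-manifold, then $2\inj Q$ is the least translation length of a non-trivial element of $\Delta$. If $Q$ is orientable we denote its Heegaard genus by $\Hg(Q)$. We have $h_p(Q)\le\rank\pi_1(Q)\le\Hg(Q)$; and if $Q$ fibers over the circle with connected fiber of genus $g$, then $\Hg(Q)\le2g+1$.
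\end{para}

The one deep result used in the proof of the main theorem is the following.

\begin{theorem}[Agol]\label{agol}
Let $M$ be a closed, orientable, hyperbolic $3$-manifold. Then:
\begin{enumerate}
\item Some finite-index subgroup of $\pi_1(M)$ embeds in a finitely generated right-angled Coxeter group.
\item Some finite-index subgroup of $\pi_1(M)$ maps onto a non-abelian free group.
\item Some finite cover of $M$ fibers over the circle.
\end{enumerate}
\end{theorem}

\begin{proof}
Assertions (2) and (3) are contained in \cite[Theorem 9.2]{Agol}. By \cite{KM} and \cite{BW}, the group $\pi_1(M)$ acts properly and cocompactly on a CAT(0) cube complex, and hence by \cite[Theorem 1.1]{Agol} it is virtually special. A finite-index subgroup therefore embeds in a finitely generated right-angled Artin group \cite{HW}, and this group embeds in a finitely generated right-angled Coxeter group \cite{DJ}.
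\end{proof}

We include a proof of the next proposition for lack of a reference, and claim no priority for it. The formulas are modeled on the $W$-graph representations of \cite{KL}, with descent sets as basis vectors.

\begin{proposition}\label{coxeter}
Every finitely generated right-angled Coxeter group $W$ acts faithfully on a free $\FF_p[t]$-module of finite rank.
\end{proposition}

\begin{proof}
The group $W$ is generated by the vertex set $S$ of a finite simple graph, subject to the relations $s^2=1$ for $s\in S$, and $su=us$ for adjacent vertices $s,u$. Let $\mathcal D$ denote the set of all subsets of $S$ whose elements are pairwise adjacent, including the empty set. For $D\in\mathcal D$ and $s\in S-D$, set
$$s*D=\{s\}\cup\{v\in D: v\text{ is adjacent to }s\}\in\mathcal D.$$
On the free $\FF_p[t]$-module with basis $(e_D)_{D\in\mathcal D}$, define endomorphisms $\rho(s)$ by
$$\rho(s)e_D=\begin{cases}-e_D&\text{if }s\in D,\\ e_D+t\,e_{s*D}&\text{if }s\notin D.\end{cases}$$
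Since $s\in s*D$, we have $\rho(s)^2=1$.

Suppose that $s$ and $u$ are adjacent. We check that $\rho(s)\rho(u)$ and $\rho(u)\rho(s)$ agree on each $e_D$. If $s,u\in D$, both fix $e_D$. If exactly one of the two vertices, say $s$, lies in $D$, then $s\in u*D$, and both send $e_D$ to $-e_D-t\,e_{u*D}$. If neither lies in $D$, then $s\notin u*D$, and
$$\rho(s)\rho(u)e_D=e_D+t\,e_{s*D}+t\,e_{u*D}+t^2e_{s*(u*D)}.$$
This expression is symmetric in $s$ and $u$, because $s*(u*D)$ consists of $s$, $u$ and the elements of $D$ adjacent to both. Thus $\rho$ defines an action of $W$.

Now let $w\ne1$ be an element of $W$, and let $s_m\cdots s_1$ be a shortest word in $S$ representing $w$. We claim:

\begin{claim}\label{descent}
There are sets $D_0=\emptyset,D_1,\ldots,D_m\in\mathcal D$ such that $s_i\notin D_{i-1}$ and $D_i=s_i*D_{i-1}$ for $i=1,\ldots,m$.
\end{claim}

To prove \ref{descent}, suppose that $D_0,\ldots,D_{i-1}$ have been constructed. By the definition of $*$, each element of $D_{i-1}$ has the form $s_j$, where $j<i$ and $s_j$ is adjacent to each of $s_{j+1},\ldots,s_{i-1}$. If $s_i$ were equal to such an element, we could cancel $s_i$ against $s_j$ and obtain a shorter word for $w$. Hence $s_i\notin D_{i-1}$, and $D_i$ is defined. This proves \ref{descent}.

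Each $\rho(s)$ raises degrees in $t$ by at most $1$. It therefore follows from \ref{descent}, by induction on $i$, that $\rho(s_i\cdots s_1)e_\emptyset$ is the sum of $t^ie_{D_i}$ and terms of degree less than $i$. Since $m\ge1$, we have $\rho(w)e_\emptyset\ne e_\emptyset$.
\end{proof}

\begin{para}\label{setup}
Let $M=\HH^3/\Gamma$ be a closed, orientable, hyperbolic $3$-manifold. By Theorem \ref{agol} and Proposition \ref{coxeter}, a finite-index subgroup of $\Gamma$ acts faithfully on a free $\FF_p[t]$-module of finite rank. The induced representation of $\Gamma$ is again faithful. We may therefore fix an injective homomorphism
$$\rho:\Gamma\to\GL_N(\FF_p[t]).$$
For each $n\ge1$ we set $\Gamma(n)=\{\gamma\in\Gamma:\rho(\gamma)\equiv I\bmod t^n\}$. This is a normal subgroup of finite index in $\Gamma$.
\end{para}

\begin{proposition}\label{congruence}
In the notation of \ref{setup}, the following assertions hold.
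\begin{enumerate}
\item For all $i,j\ge1$ we have $[\Gamma(i),\Gamma(j)]\le\Gamma(i+j)$, and $\gamma^p\in\Gamma(pi)$ for every $\gamma\in\Gamma(i)$.
\item For every $i\ge1$, the group $\Gamma(i)/\Gamma(i+1)$ is a $p$-group of order at most $p^{N^2}$.
\item There is a constant $\kappa>0$ such that for every $n\ge1$, every non-trivial element of $\Gamma(n)$ has translation length at least $2\kappa n$.
\end{enumerate}
\end{proposition}

\begin{proof}
Matrices $I+t^iA$ and $I+t^jB$ commute modulo $t^{i+j}$, and $(I+t^iA)^p=I+t^{pi}A^p$. This proves (1). The map which sends $\gamma$ to the coefficient of $t^i$ in $\rho(\gamma)$ is a homomorphism from $\Gamma(i)$ to the additive group of $N\times N$ matrices over $\FF_p$, and its kernel is $\Gamma(i+1)$. This proves (2).

To prove (3), fix a finite symmetric generating set for $\Gamma$, with word length $|\cdot|$. Let $d\ge1$ be an upper bound for the degrees of the matrix entries of the generators. If $1\ne\gamma\in\Gamma(n)$, then $\rho(\gamma)-I$ has a non-zero entry divisible by $t^n$, and hence $n\le d\,|\gamma|$.

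Fix a point $x\in\HH^3$. By the \v Svarc--Milnor lemma, there is a constant $A$ such that $|\gamma|\le A\,(\operatorname{dist}(x,\gamma\cdot x)+1)$ for every $\gamma\in\Gamma$. Let $\gamma$ be a non-trivial element of $\Gamma(n)$, with translation length $\ell$. Since $\Gamma(n)$ is normal, we may assume after a conjugation that the axis of $\gamma$ passes within distance $\operatorname{diam}M$ of $x$. Then
$$n\le dA\,(\ell+2\operatorname{diam}M+1).$$
As $\ell\ge2\inj M$, the right-hand side is at most a constant multiple of $\ell$.
\end{proof}

\section{The Subquotient Lemma}\label{subquotient section}

\begin{definition}
Let $P$ be a finite group. A {\it subquotient} of $\FF_p[P]$ is a module $U/U'$, where $U'\subset U$ are left ideals of $\FF_p[P]$. We call it {\it trivial} if every element of $P$ acts on it as the identity.
\end{definition}

\begin{lemma}\label{subquotient}
Let $Q$ be a closed, orientable $3$-manifold with $h_p(Q)\ge3$, and let $Q'$ be a finite regular cover of $Q$ with covering group $P$. If $\FF_p[P]$ has a trivial subquotient of dimension $a$, then
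$$h_p(Q')\ge\frac{h_p(Q)-3}{2}\,a.$$
\end{lemma}

\begin{proof}
Set $A=\FF_p[P]$. We may assume that $a$ is the {\it largest} dimension of a trivial subquotient of $A$. Let $U/U'$ be a trivial subquotient of this dimension.

Every finite-dimensional $A$-module $X$ defines a local coefficient system on $Q$, and we set $h^i(X)=\dim H^i(Q;X)$. Cochains on $Q$ with coefficients in $A$ are the same as $\FF_p$-valued cochains on $Q'$, so that $h^1(A)=h_p(Q')$. Since $U/U'$ is trivial, we have $h^1(U/U')=a\,h_p(Q)$. Since $\chi(Q)=0$, for every $X$ we have
\begin{equation}\label{euler}
h^0(X)-h^1(X)+h^2(X)-h^3(X)=0.
\end{equation}

We claim:
\begin{claim}\label{ends}
If $X$ is any subquotient of $A$, then $h^0(X)\le a$ and $h^3(X)\le a$.
\end{claim}

Indeed, $H^0(Q;X)$ is the submodule of $P$-invariant vectors in $X$. By Poincar\'e duality $H^3(Q;X)$ is isomorphic to $H_0(Q;X)$, which is the largest quotient of $X$ on which $P$ acts trivially. Both are trivial subquotients of $A$, so \ref{ends} follows from the maximality of $a$.

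If $X$ is a left ideal of $A$, we have an exact sequence
$$H^0(Q;A/X)\to H^1(Q;X)\to H^1(Q;A).$$
In view of \ref{ends}, this gives $h^1(X)\le h_p(Q')+a$. In particular
\begin{equation}\label{upper}
h^1(U)\le h_p(Q')+a.
\end{equation}
Taking $X=U'$, and using (\ref{euler}) and \ref{ends}, we also find that
\begin{equation}\label{lower}
h^2(U')\le h^1(U')+h^3(U')\le h_p(Q')+2a.
\end{equation}
Finally, consider the exact sequence
$$H^1(Q;U)\to H^1(Q;U/U')\to H^2(Q;U').$$
Combining it with (\ref{upper}) and (\ref{lower}), we obtain $a\,h_p(Q)\le2h_p(Q')+3a$, as required.
\end{proof}

\section{The Filtration Lemma}\label{filtration section}

\begin{definition}
A {\it $p$-filtration} of a finite group $P$ is a sequence of subgroups $P=P_1\ge P_2\ge\cdots$, with $P_i=\{1\}$ for large $i$, such that for all $i,j\ge1$ we have $[P_i,P_j]\le P_{i+j}$, and $g^p\in P_{pi}$ for every $g\in P_i$. These conditions imply that each $P_i$ is normal in $P$, and that $P_i/P_{i+1}$ is an elementary abelian $p$-group. If $d_i$ denotes the dimension of $P_i/P_{i+1}$ over $\FF_p$, we define the {\it spread} of the filtration to be
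$$\Big(\sum_{i\ge1}d_i\,i^2\Big)^{1/2}.$$
\end{definition}

\begin{lemma}\label{filtration}
Suppose that a finite group $P$ has a $p$-filtration of spread at most $T$, where $T\ge1$. Then $\FF_p[P]$ has a trivial subquotient of dimension at least $|P|/(3pT)$.
\end{lemma}

\begin{proof}
For each $k\ge0$, let $E_k$ denote the subspace of $\FF_p[P]$ spanned by all products
$$(g_1-1)\cdots(g_r-1),\qquad r\ge0,\quad g_j\in P_{i_j},\quad i_1+\cdots+i_r\ge k.$$
Then $\FF_p[P]=E_0\supset E_1\supset\cdots$, and $E_kE_l\subset E_{k+l}$. In particular each $E_k$ is an ideal, and $(g-1)E_k\subset E_{k+1}$ for every $g\in P$. Thus each $E_k/E_{k+1}$ is a trivial subquotient.

Choose $n$ with $P_n=\{1\}$. A non-zero product of the above form has $i_j<n$ for every $j$, and hence $r\ge k/n$. Since $P$ is a $p$-group, the augmentation ideal of $\FF_p[P]$ is nilpotent, and it follows that $E_k=0$ for large $k$. The graded algebra $G=\bigoplus_kE_k/E_{k+1}$ therefore has dimension $|P|$.

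For $g\in P_i$, let $\lambda_i(g)$ denote the class of $g-1$ in $E_i/E_{i+1}$. These elements generate the algebra $G$. In $\FF_p[P]$ we have the identities
\begin{gather*}
gh-1=(g-1)+(h-1)+(g-1)(h-1),\\
(g-1)(h-1)-(h-1)(g-1)=(ghg^{-1}h^{-1}-1)hg,\\
(g-1)^p=g^p-1.
\end{gather*}
By the first identity, $\lambda_i$ is a homomorphism from $P_i$ to $E_i/E_{i+1}$; it vanishes on $P_{i+1}$. By the other two, for $g\in P_i$ and $h\in P_j$ we have
\begin{equation}\label{brackets}
\lambda_i(g)\lambda_j(h)-\lambda_j(h)\lambda_i(g)=\lambda_{i+j}(ghg^{-1}h^{-1}),\qquad \lambda_i(g)^p=\lambda_{pi}(g^p).
\end{equation}

For each $i$, choose $d_i$ elements of $P_i$ which map to a basis of $P_i/P_{i+1}$, and assign them the weight $i$. List all the chosen elements as $y_1,\ldots,y_m$, with weights $w_1,\ldots,w_m$. Thus $p^m=|P|$ and $\sum_jw_j^2\le T^2$. Set $x_j=\lambda_{w_j}(y_j)$. We claim:

\begin{claim}\label{basis}
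The monomials $x_1^{a_1}\cdots x_m^{a_m}$, with $0\le a_j<p$ for every $j$, form a basis of $G$.
\end{claim}

To prove \ref{basis}, note that every $\lambda_i(g)$ is a linear combination of the $x_j$. Hence the $x_j$ generate $G$; and by (\ref{brackets}), all the elements $x_jx_l-x_lx_j$ and $x_j^p$ are linear combinations of $x_1,\ldots,x_m$. It follows that any product of $r$ of the $x_j$ can be put in increasing order, at the cost of adding a linear combination of products with fewer than $r$ factors. If some exponent in the ordered product is at least $p$, that product is itself such a linear combination. By induction on $r$, the monomials in \ref{basis} span $G$. Since there are $p^m=\dim G$ of them, \ref{basis} is proved.

The monomial $x_1^{a_1}\cdots x_m^{a_m}$ is homogeneous of degree $\sum_ja_jw_j$. Let us regard $a_1,\ldots,a_m$ as independent random variables, each uniformly distributed on $\{0,\ldots,p-1\}$, and set $Z=\sum_ja_jw_j$. According to \ref{basis}, we have
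$$\dim E_k/E_{k+1}=|P|\cdot\operatorname{Prob}(Z=k).$$
The variance of $Z$ is
$$\sigma^2=\frac{p^2-1}{12}\sum_jw_j^2\le\frac{p^2T^2}{12}.$$
By Chebyshev's inequality, $Z$ lies within $2\sigma$ of its mean with probability at least $3/4$. The number of integers in this range is at most $4\sigma+1$, which is at most $2pT$ since $pT\ge2$. Hence for some $k$ we have $\operatorname{Prob}(Z=k)\ge3/(8pT)\ge1/(3pT)$, and $E_k/E_{k+1}$ is the required subquotient.
\end{proof}

\begin{corollary}\label{ratio}
Let $Q$ be a closed, orientable, hyperbolic $3$-manifold with $h_p(Q)\ge3$. Let $Q'$ be a finite regular cover of $Q$ whose covering group $P$ has a $p$-filtration of spread at most $T$, where $T\ge1$. Then
$$\frac{h_p(Q')}{\vol Q'}\ge\frac1{6pT}\cdot\frac{h_p(Q)-3}{\vol Q}.$$
\end{corollary}

\begin{proof}
This follows from Lemmas \ref{subquotient} and \ref{filtration}, since $\vol Q'=|P|\vol Q$.
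\end{proof}

\section{Proof of the Main Theorem}\label{main section}

\begin{para}\label{base}
Let $M=\HH^3/\Gamma$ be a closed, orientable, hyperbolic $3$-manifold. We use the notation of \ref{setup}, and we let $\kappa$ be given by Proposition \ref{congruence}.

By Theorem \ref{agol}, there are finite-index subgroups $\Gamma'$ and $\Gamma''$ of $\Gamma$ such that $\Gamma'$ maps onto a non-abelian free group and $\HH^3/\Gamma''$ fibers over the circle. After passing to a finite-index subgroup of $\Gamma'$, we may assume that the free group has rank at least $4$. Let $\Delta$ denote the intersection of all the conjugates of $\Gamma'\cap\Gamma''\cap\Gamma(1)$ in $\Gamma$, and set $M_0=\HH^3/\Delta$. Then $\Delta$ is a finite-index normal subgroup of $\Gamma$ which is contained in $\Gamma(1)$ and maps onto the free group $F_4$ of rank $4$. In particular $h_p(M_0)\ge4$. Furthermore, $M_0$ fibers over the circle.

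We set $\Delta(n)=\Delta\cap\Gamma(n)$, so that $\Delta(1)=\Delta$. The assertions of Proposition \ref{congruence} remain true with the groups $\Delta(n)$ in place of the groups $\Gamma(n)$.
\end{para}

Main Theorem \ref{main} is contained in the case $\alpha=3/2$ of the following result.

\begin{theorem}\label{restated}
Let $M$ be a closed, orientable, hyperbolic $3$-manifold, let $p$ be a prime, and let $\alpha\ge3/2$ be a real number. Then there exist constants $c,C>0$ and a tower $(M_n)$ of finite regular covers of $M$, whose volumes $V_n$ tend to infinity, such that for every $n$ we have $\inj M_n\ge c\log V_n$ and
$$\frac{c\,V_n}{(\log V_n)^\alpha}\le h_p(M_n)\le\rank\pi_1(M_n)\le\Hg(M_n)\le\frac{C\,V_n}{(\log V_n)^\alpha}.$$
\end{theorem}

\begin{proof}
We use the notation of \ref{base}. Let $H\cong\ZZ^b$ denote the quotient of $H_1(M_0;\ZZ)$ by its torsion subgroup, and let $\pi:\Delta\to H$ be the natural homomorphism. For each real number $x\ge1$, let $q(x)$ denote the least of the numbers $1,p,p^2,\ldots$ which is at least $x$. Then $x\le q(x)<px$ and $q(px)=p\,q(x)$.

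For each $n\ge1$, set
$$q_n=q(n^\alpha),\qquad K_n=\Delta(n)\cap\pi^{-1}(q_nH),\qquad M_n=\HH^3/K_n.$$
Since $\pi^{-1}(q_nH)$ is a characteristic subgroup of $\Delta$, the groups $K_n$ form a decreasing sequence of finite-index normal subgroups of $\Gamma$. Thus $(M_n)$ is a tower of finite regular covers of $M$.

By Proposition \ref{congruence} we have
\begin{equation}\label{thick}
\inj M_n\ge\kappa n
\end{equation}
and $V_n\le p^{N^2n}q_n^b\vol M_0$. On the other hand, (\ref{thick}) shows that $M_n$ contains an embedded open ball of radius $\kappa n$, whose volume grows exponentially with $n$. Hence there are constants $c_1,C_1>0$ such that for all sufficiently large $n$ we have
\begin{equation}\label{logvol}
c_1n\le\log V_n\le C_1n.
\end{equation}

We claim:
\begin{claim}\label{small spread}
The group $\Delta/K_n$ has a $p$-filtration of spread at most $q_n\sqrt{N^2+b}$.
\end{claim}

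To prove \ref{small spread}, we fix $n$, and for each $i\ge1$ we set
$$B_i=\Delta(\min(i,n)),\qquad L_i=\min(q(i),q_n)H,\qquad\Theta_i=B_i\cap\pi^{-1}(L_i).$$
The groups $\Theta_i$ decrease, $\Theta_1=\Delta$, and since $q_n\ge n$ we have $\Theta_i=K_n$ for $i\ge q_n$. By Proposition \ref{congruence} we have $[B_i,B_j]\le B_{i+j}$, and the $p$-th power of any element of $B_i$ lies in $B_{pi}$. The group $H$ is abelian, and $pL_i\le L_{pi}$. Hence the groups $\Theta_i/K_n$ form a $p$-filtration of $\Delta/K_n$.

The group $\Theta_i/\Theta_{i+1}$ embeds in $(B_i/B_{i+1})\times(L_i/L_{i+1})$. The first factor has order at most $p^{N^2}$, and is trivial for $i\ge n$. The second factor has order $p^b$ if $i$ is one of the numbers $1,p,p^2,\ldots$ less than $q_n$, and is trivial otherwise. The square of the spread is therefore at most
$$N^2\sum_{i<n}i^2+b\sum_{p^j<q_n}p^{2j}\le N^2n^3+b\,q_n^2.$$
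Since $\alpha\ge3/2$ we have $n^3\le q_n^2$, and \ref{small spread} follows.

We now apply Corollary \ref{ratio} with $Q=M_0$ and $Q'=M_n$. Since $h_p(M_0)\ge4$, we obtain
\begin{equation}\label{homology bound}
h_p(M_n)\ge\frac{1}{6p\sqrt{N^2+b}\,\vol M_0}\cdot\frac{V_n}{q_n}.
\end{equation}

For the upper bound, choose a fibration of $M_0$ over the circle with connected fiber $\Sigma$, say of genus $g$. The associated surjection $\phi:\Delta\to\ZZ$ factors through $H$, so that $\phi(K_n)\le q_n\ZZ$. Hence $M_n$ fibers over the circle, with a connected fiber which covers $\Sigma$ with degree
$$e=\frac{[\Delta:K_n]}{[\ZZ:\phi(K_n)]}\le\frac{V_n}{q_n\vol M_0}.$$
This fiber has genus $e(g-1)+1\le eg$, and therefore
\begin{equation}\label{genus bound}
\Hg(M_n)\le 2eg+1\le\frac{3g}{\vol M_0}\cdot\frac{V_n}{q_n}.
\end{equation}

By (\ref{logvol}), the ratio $q_n/(\log V_n)^\alpha$ lies between two positive constants for all sufficiently large $n$. After we discard finitely many terms of the tower, the theorem follows from (\ref{thick}), (\ref{logvol}), (\ref{homology bound}) and (\ref{genus bound}).
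\end{proof}

\begin{remark}\label{limits}
Lemma \ref{subquotient}, applied to a fixed hyperbolic manifold $Q$, cannot give a linear lower bound for covers $Q'$ whose injectivity radius tends to infinity. To see this, fix an element of $\pi_1(Q)$ of translation length $\ell>0$. Its image $g\in P$ has some order $r\ge2(\inj Q')/\ell$. If we let a variable $z$ act as $g$, then $\FF_p[P]$ is generated by $|P|/r$ elements over the principal ideal domain $\FF_p[z]$, and so is each of its subquotients. A trivial subquotient therefore has dimension at most $\ell\,|P|/(2\inj Q')$.
\end{remark}

\section{Prescribed volumes}

\begin{proof}[Proof of Theorem \ref{prescribed}]
We use the notation of \ref{base}, and set $v=\vol M_0$. Given $R\ge1$, let $n$ be the least integer with $\kappa n\ge R$; thus $n\le(1+1/\kappa)R$. The group $P=\Delta/\Delta(n)$ is a $p$-group of order at most $p^{N^2n}$. Hence there is a constant $C$, independent of $R$, such that $v|P|\le e^{CR}$. By Proposition \ref{congruence}, the images of the groups $\Delta(i)$ form a $p$-filtration of $P$ whose spread is at most $Nn^{3/2}$.

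Suppose that $V\ge e^{CR}$, and set $x=V/(v|P|)\ge1$. Let $j$ be the largest integer which is prime to $p$ and is at most $x$. Then $j\ge1$ and $j>x-2$, so that $x/3\le j\le x$.

The group $F_4$ has a normal subgroup of index $j$, which is free of rank $3j+1$. Let $\Lambda$ denote its preimage in $\Delta$, and set $Q_0=\HH^3/\Lambda$. Then
$$\vol Q_0=jv\qquad\text{and}\qquad h_p(Q_0)-3\ge3j-2\ge j.$$
The index of the image of $\Lambda$ in $P$ is a power of $p$ which divides $j$. Hence $\Lambda$ maps onto $P$, and $Q=\HH^3/(\Lambda\cap\Delta(n))$ is a regular cover of $Q_0$ with covering group $P$. Its volume is $jv|P|$, which lies between $V/3$ and $V$. By Proposition \ref{congruence} we have $\inj Q\ge\kappa n\ge R$. Finally, Corollary \ref{ratio} gives
$$h_p(Q)\ge\frac{\vol Q}{6pNv\,n^{3/2}}\ge\frac{1}{18pNv\,(1+1/\kappa)^{3/2}}\cdot\frac{V}{R^{3/2}},$$
as required.
\end{proof}

\begin{proof}[Proof of Corollary \ref{counting}]
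By the Kazhdan--Margulis theorem \cite{KaM}, there is a constant $v_0>0$ which is a lower bound for the covolume of every discrete subgroup of $\Isom(\HH^3)$. If $\Lambda$ is a cocompact discrete subgroup of covolume at most $V$, then its normalizer $\mathcal N(\Lambda)$ in $\Isom(\HH^3)$ is discrete, and hence $[\mathcal N(\Lambda):\Lambda]\le V/v_0$.

We apply Theorem \ref{prescribed} with $p=2$ and with $V/2$ in place of $V$. This gives constants $c_0,C_0>0$ such that whenever $R\ge1$ and $V\ge e^{C_0R}$, there is a cover $Q=\HH^3/\Lambda$ of $M$ with
$$\inj Q\ge R,\qquad\vol Q\le V/2,\qquad h:=h_2(Q)\ge c_0V/R^{3/2}.$$
The group $\Lambda$ has $2^h-1$ subgroups of index $2$. Each of them defines a cover of $M$ with volume at most $V$ and injectivity radius at least $R$.

Let $\Lambda'$ be one of these subgroups. Any other one which defines an isometric manifold has the form $g\Lambda'g^{-1}$ for some $g\in\Isom(\HH^3)$. The group $g^{-1}\Lambda g$ then contains $\Lambda'$ with index $2$, and so corresponds to an element of order $2$ in $\mathcal N(\Lambda')/\Lambda'$. Hence there are at most $V/v_0$ possibilities for $g^{-1}\Lambda g$. If $g$ and $g_1$ give the same group, then $g_1g^{-1}\in\mathcal N(\Lambda)$, so that $g_1\Lambda'g_1^{-1}$ is conjugate to $g\Lambda'g^{-1}$ by an element of $\mathcal N(\Lambda)$. Since $g\Lambda'g^{-1}$ is normal in $\Lambda$, it has at most $V/v_0$ such conjugates. Thus each isometry class arises from at most $(V/v_0)^2$ of the subgroups, and the number of isometry classes is at least
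$$(2^h-1)\,v_0^2/V^2.$$

Now suppose that $V\ge e^{CR}$, where $C\ge\max(C_0,1)$. Then $R\le\log V$, so that $h\ge c_0V/(\log V)^{3/2}$; and $V\ge e^C$. If $C$ is sufficiently large, it follows that $(2^h-1)v_0^2/V^2\ge e^{h/2}$. This proves the corollary with $c=c_0/2$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Agol} I. Agol, The virtual Haken conjecture, with an appendix by I. Agol, D. Groves and J. Manning, {\it Doc. Math.} 18 (2013), 1045--1087.

\bibitem{ALM} I. Agol, C. J. Leininger and D. Margalit, Pseudo-Anosov stretch factors and homology of mapping tori, {\it J. Lond. Math. Soc.} 93 (2016), 664--682.

\bibitem{ACCS} J. W. Anderson, R. D. Canary, M. Culler and P. B. Shalen, Free Kleinian groups and volumes of hyperbolic $3$-manifolds, {\it J. Differential Geom.} 43 (1996), 738--782.

\bibitem{BLLS} N. Bergeron, P. Linnell, W. L\"uck and R. Sauer, On the growth of Betti numbers in $p$-adic analytic towers, {\it Groups Geom. Dyn.} 8 (2014), 311--329.

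\bibitem{BW} N. Bergeron and D. T. Wise, A boundary criterion for cubulation, {\it Amer. J. Math.} 134 (2012), 843--859.

\bibitem{BS} P. Buser and P. Sarnak, On the period matrix of a Riemann surface of large genus, {\it Invent. Math.} 117 (1994), 27--56.

\bibitem{CE} F. Calegari and M. Emerton, Mod-$p$ cohomology growth in $p$-adic analytic towers of $3$-manifolds, {\it Groups Geom. Dyn.} 5 (2011), 355--366.

\bibitem{CS} M. Culler and P. B. Shalen, $4$-free groups and hyperbolic geometry, {\it J. Topol.} 5 (2012), 81--136.

\bibitem{DJ} M. W. Davis and T. Januszkiewicz, Right-angled Artin groups are commensurable with right-angled Coxeter groups, {\it J. Pure Appl. Algebra} 153 (2000), 229--235.

\bibitem{DS} L. F. Di Cerbo and M. Stern, Price inequalities and Betti number growth on manifolds without conjugate points, arXiv:1704.06354.

\bibitem{GS} R. K. Guzman and P. B. Shalen, The geometry of $k$-free hyperbolic $3$-manifolds, arXiv preprint, February 2018.

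\bibitem{GSI} R. K. Guzman and P. B. Shalen, The ratio of homology rank to hyperbolic volume, I, arXiv:2110.14847.

\bibitem{GSII} R. K. Guzman and P. B. Shalen, The ratio of homology rank to hyperbolic volume, II, arXiv:2207.00040.

\bibitem{HW} F. Haglund and D. T. Wise, Special cube complexes, {\it Geom. Funct. Anal.} 17 (2008), 1551--1620.

\bibitem{Jennings} S. A. Jennings, The structure of the group ring of a $p$-group over a modular field, {\it Trans. Amer. Math. Soc.} 50 (1941), 175--185.

\bibitem{KM} J. Kahn and V. Markovic, Immersing almost geodesic surfaces in a closed hyperbolic three manifold, {\it Ann. of Math.} 175 (2012), 1127--1190.

\bibitem{KL} D. Kazhdan and G. Lusztig, Representations of Coxeter groups and Hecke algebras, {\it Invent. Math.} 53 (1979), 165--184.

\bibitem{KaM} D. Kazhdan and G. Margulis, A proof of Selberg's hypothesis, {\it Mat. Sb.} 75 (1968), 163--168.

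\bibitem{Lackenby} M. Lackenby, New lower bounds on subgroup growth and homology growth, {\it Proc. Lond. Math. Soc.} 98 (2009), 271--297.

\bibitem{Lazard} M. Lazard, Sur les groupes nilpotents et les anneaux de Lie, {\it Ann. Sci. \'Ecole Norm. Sup.} 71 (1954), 101--190.

\bibitem{Lueck} W. L\"uck, Approximating $L^2$-invariants by their finite-dimensional analogues, {\it Geom. Funct. Anal.} 4 (1994), 455--481.

\bibitem{SW} P. B. Shalen and P. Wagreich, Growth rates, $\ZZ_p$-homology, and volumes of hyperbolic $3$-manifolds, {\it Trans. Amer. Math. Soc.} 331 (1992), 895--917.

\end{thebibliography}

\end{document}
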